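\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ASL}{\mathrm{ASL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Poisson statistics for the values of quadratic forms in thin cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the values of a quadratic form at integral points on the scale of their mean spacing. For every nondegenerate form in $d\geq5$ variables, we show that the values taken in most thin cones have the local statistics of a Poisson process. In particular, any number of consecutive gaps are asymptotically independent and exponentially distributed. No Diophantine condition is needed and there is no average over forms. The same holds for every smooth homogeneous function whose level sets have nonzero curvature, which gives a microlocal form of the Berry--Tabor conjecture. The proof does not compute correlations of high order. Using Hecke operators, we show that a non-Poisson limit would be so rigid that it could exhibit only polynomially many patterns, and that its symmetries would force more patterns than this.
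\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

Let $Q$ be a nondegenerate real quadratic form in $d\geq5$ variables. If $Q$ is not proportional to a rational form, then its values at integral points are equidistributed. This is due to Eskin, Margulis and Mozes \cite{EMM1} in the indefinite case; see \cite{BGHM} for effective results and for definite forms. Sargent \cite{Sarg} found, for $n\leq d$, the asymptotic number of $n$-tuples of integral points of norm at most $T$ for which the differences $Q(v_i)-Q(v_{i+1})$ lie in fixed intervals.

A fixed interval contains about $T^{d-2}$ values, so these results are laws of large numbers. The finer question is what one sees in an interval that contains a bounded number of values. The expected answer is a Poisson process. To prove this by counting, one would need the $n$-point correlations on the scale of the mean spacing for every $n$, and for large $n$ these lie far beyond square-root cancellation. We obtain the Poisson law in a different way, for the integral points in a thin cone.

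\subsection{Statement of results}

Let $\omega$ be a unit vector with $Q(\omega)>0$, and let $C(\omega,\delta)$ be the cone of vectors making an angle less than $\delta$ with $\omega$. Let $\lambda_1\leq\lambda_2\leq\dots$ be the numbers
\[
\lambda(v)=\Vol\{w\in C(\omega,\delta):Q(w)\leq Q(v)\},\qquad v\in\Z^d\cap C(\omega,\delta),\quad Q(v)\leq T^2 .
\]
These are the values of a multiple of $Q^{d/2}$, normalised to have mean spacing one. For bounded intervals $I_1,\dots,I_{n-1}\subset[0,\infty)$, let $P^n_Q(I_1,\dots,I_{n-1};\omega,\delta,T)$ be the proportion of indices $j$ such that $\lambda_{j+i}-\lambda_{j+i-1}\in I_i$ for $1\leq i<n$.

\begin{thm}\label{thm:main}
For every $d\geq5$ there is $\kappa_d>0$ with the following property. Let $Q$ be any nondegenerate quadratic form on $\R^d$, and let $\delta=\delta(T)$ satisfy
\begin{equation}\label{eq:range}
T^d\delta^{d+1}\to\infty,\qquad T^d\delta^{d+1}\leq T^{\kappa_d}.
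\end{equation}
Then, for every $n\geq2$ and all $I_1,\dots,I_{n-1}$,
\[
P^n_Q(I_1,\dots,I_{n-1};\omega,\delta,T)\longrightarrow\prod_{i=1}^{n-1}\int_{I_i}e^{-s}\,ds\qquad(T\to\infty)
\]
in measure on $\{\omega\in S^{d-1}:Q(\omega)>0\}$.
\end{thm}

Only the curvature of the level sets matters. Theorem \ref{thm:main} is the case $h=\sqrt Q$, $a=0$ of the next statement.

\begin{thm}\label{thm:ham}
Let $d\geq5$ and $a\in\R^d$. Let $h$ be a smooth positive function on an open cone in $\R^d$, homogeneous of degree one, such that $\{h=1\}$ has nowhere vanishing Gaussian curvature. Then Theorem \ref{thm:main} holds, for $\omega$ in that cone, with $Q$ replaced by $h^2$ and $\Z^d$ by $\Z^d+a$.
\end{thm}

Both theorems rest on a limit law for random lattices in a fixed dimension. Write $m=d-1$.

\begin{thm}\label{thm:lattice}
Let $d\geq5$, let $Q_0$ be a nondegenerate quadratic form on $\R^m$, and let $\Lambda$ be a Haar-random affine lattice of covolume $1/N$ in $\R^m\times\R$. As $N\to\infty$, the point process
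\[
\{(x,N(t-Q_0(x))):(x,t)\in\Lambda\}
\]
converges in distribution to the Poisson process of intensity one on $\R^d$.
\end{thm}

\begin{rem}
Each cone in Theorem \ref{thm:main} contains $\gg T^{2d/(d+1)}$ values. The quantity $T^d\delta^{d+1}$ measures, in mean spacings, how far the level set departs from its tangent plane inside the cone. So the first condition in \eqref{eq:range} says that the curvature is visible. When it is not, one is looking at the values of a linear form, whose statistics are known not to be Poisson \cite{Mar1}.
\end{rem}

\subsection{The Berry--Tabor conjecture}

Berry and Tabor \cite{BT} conjectured that the energy levels of a generic integrable system have Poisson statistics. For a flat torus the levels are the values of a positive definite form. The pair correlation is known for almost all two-dimensional tori \cite{Sarn}, for Diophantine ones \cite{EMM2}, for tori with a Diophantine flux \cite{Mar2}, and for Diophantine three-dimensional boxes \cite{KMW}. VanderKam \cite{VK} obtained the $n$-point correlation for almost all tori of dimension $d\geq2n$, and the triple correlation in dimension two is known on average \cite{ABR}. None of these results determines the gap distribution. Full Poisson laws were proved by Sinai \cite{Sin} and Major \cite{Maj} for lattice points near rough random curves, and by S\"odergren \cite{Sod} and Klartag \cite{Kla} for random lattices whose dimension tends to infinity. In those results the number of random parameters is unbounded.

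Theorem \ref{thm:ham} gives the full Poisson law for a fixed Hamiltonian, for the levels whose quantum numbers point in nearly the same direction. It does not prove the conjecture for the whole spectrum. The constant $\kappa_d$ is small, and we do not show that the many different cones are jointly independent. Since rational forms are allowed, no argument that applies to all forms could treat the whole spectrum.

\subsection{Outline of the paper and summary of the methods}

Theorem \ref{thm:ham} follows from Theorem \ref{thm:lattice} and the equidistribution of horospheres, as in \cite{Mar1,EM}. To prove Theorem \ref{thm:lattice} we suppose that some limit $\xi$ is not Poisson. In Section \ref{sec:setup} we show that $\xi$ is invariant under all shears $(x,y)\mapsto(x,y+\phi(x))$ with $\phi$ quadratic, and that a point of $\xi$ biases the points lying away from it.

In Section \ref{sec:hecke} we average over the sublattices through a point. A spectral gap turns the bias into an almost deterministic test for the presence of that point, and we show that the test has few false positives. In Section \ref{sec:rigid} we deduce that two configurations which nearly agree up to height $H$ also nearly agree up to height $KH$. Their discrepancy is then described by a finite-dimensional space $\mathfrak L$ of differential operators. This bounds the number of patterns of height $H$ by about $H^{\dim\mathfrak L}$. Shear invariance gives a larger lower bound, and the contradiction is drawn in Section \ref{sec:proof}. Two self-contained estimates are left to Section \ref{sec:aux}.

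Several ingredients are borrowed. Shear invariance as a route to the Poisson law comes from the theory of line processes \cite{Pap}, where lattices show that it is not enough by itself \cite{Kal}. Following two nearby orbits until they separate is Ratner's method \cite{Rat}. The passage from a mean value property to finite dimension is in the spirit of \cite{Kle}. Lemma \ref{lem:rare} imitates the level-one inequality for Boolean functions. Hecke averages at two primes were used recently, in a different way, for the pair correlation of $\alpha n^2$ \cite{Hil}.

\section{Set up}\label{sec:setup}

Until Section \ref{sec:proof} we fix $d\geq5$ and $Q_0$. Implied constants never depend on $N$, or on the parameters $q$ and $H$ introduced later.

\subsection{Random lattices}

Let $\A=\R\times\A_f$ be the adeles. Let $g$ be Haar-random in $\ASL_d(\A)/\ASL_d(\Q)$. For $(v,u)\in g\Q^d\subset\R^d\times\A_f^d$ put $(x,t)=N^{-1/d}v$ and $y=N(t-Q_0(x))$. The map $v\mapsto(x,y)$ preserves volume. Let $\Pi_N$ be the resulting random set of points $z=(x,y,u)$. We call $u$ the \emph{label} of $z$. The points with label in $\Zh^d$ form a process $\xi_N$, which is the process of Theorem \ref{thm:lattice} once the labels are forgotten. We give $\Zh^d$ measure one.

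We use two classical facts \cite{Weil,Rog,Sch}. For $k\leq d$, the expected sum of an integrable function over the affinely independent $k$-tuples of $g\Q^d$ is its integral. In particular
\begin{equation}\label{eq:var}
\E\sum_{z\in\Pi_N}f(z)=\int f,\qquad\operatorname{Var}\sum_{z\in\Pi_N}f(z)=\int f^2 .
\end{equation}
Secondly, for $k\leq3$ the number of points of a Haar-random linear lattice in a set of volume $v\geq1$ has $k$th moment $v^k+O(v^{k-1})$. Hence such a set contains on average $O(v^3)$ affinely dependent quadruples of an affine lattice.

The law of $\Pi_N$ is invariant under translations of $\R^d$, under $\SO(Q_0)$ acting on $x$, under the shears $y\mapsto y+\langle b,x\rangle$, and under $\ASL_d(\A_f)$ acting on labels. Indeed, all these maps come from $\ASL_d(\A)$. For an integer $r\geq1$ the law is also invariant under
\begin{equation}\label{eq:scale}
a_r(x,y,u)=(x/\mu_r,\ y/\mu_r^2,\ u/r),\qquad\mu_r=r^{d/(d+1)},
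\end{equation}
which is $r^{-1}$ times an element of $\SL_d(\A)$.

By \eqref{eq:var} the processes $\Pi_N$ are tight. We fix a sequence of $N$ along which $\Pi_N\to\Pi$ and $\xi_N\to\xi$ in distribution. The limit has the same symmetries. Its intensity is Haar measure, its pair correlation is at most Haar measure, and the variance in \eqref{eq:var} is at most $\int f^2$.

Let $V$ be the space of polynomials in $x$ of degree at most two. Write $\Pi-\phi$ for the image of $\Pi$ under $y\mapsto y-\phi(x)$. The unimodular map $(x,t)\mapsto(e^{A/N}x,e^{-\operatorname{tr}A/N}t)$ changes $x$ by $O(1/N)$ and $y$ by $-2Q_0(x,Ax)-(\operatorname{tr}A)Q_0(x)+O(1/N)$, locally uniformly. Every quadratic form arises in this way. Hence $\Pi-\phi$ has the law of $\Pi$ for every $\phi\in V$.

\emph{We assume that $\xi$, with its labels forgotten, is not Poisson of intensity one, and we seek a contradiction.}

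\subsection{Tests}

A \emph{test of level $M$} is a functional $F=\exp(-\sum_zf(z))$, where $f\geq0$ is smooth and compactly supported on $\R^d\times\Zh^d$ and depends on the label only modulo $M$. Let $g_N(F;z)$ be the Palm expectation of $F(\xi_N)$ given $z\in\Pi_N$. Under the Palm law the other points have Haar intensity. So, by translation invariance, $g_N(F;z)$ is Lipschitz in $(x,y)$, uniformly in $N$ and $u$. It therefore converges locally uniformly to the Palm expectation $g(F;z)$ for $\Pi$. By \eqref{eq:var} and Bessel's inequality,
\begin{equation}\label{eq:bessel}
\int_{\R^d\times\A_f^d}|g_N(F;z)-\E F(\xi_N)|^2\,dz\leq1 .
\end{equation}
In particular $g(F;z)\to\E F(\xi)$ as $|y|\to\infty$.

\begin{lem}\label{lem:S}
Let $F$ have level one, let $\beta>0$, and put $S_N=\{z:|g_N(F;z)-\E F(\xi_N)|\geq\beta/4\}$. Then $S_N$ has bounded measure. There are integers $J$ and $k$, independent of $N$, such that all labels of $S_N$ lie in $J^{-1}\Zh^d$, and among any $k$ points of $S_N$ two have real parts at distance at most one.
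\end{lem}

\begin{proof}
The function $g_N(F;z)$ depends on $u$ only through its order in $(\A_f/\Zh)^d$, and the number of elements of order $j$ tends to infinity with $j$. All the claims now follow from \eqref{eq:bessel} and the Lipschitz bound.
\end{proof}

\begin{lem}\label{lem:tests}
Let $e\in\R^m$ be a unit vector and let $p$ be a prime.
\begin{enumerate}
\item There is a test $F$ of level one, supported in $\langle x,e\rangle<0$, with $g(F;0)\neq\E F(\xi)$.
\item There is a test $F$ of level $p$ such that $g(F;(0,0,u))$ is not constant in $u\in\Zh^d$, and whose function $f$ vanishes near $\langle x,e\rangle=0$ and does not depend on the label where $\langle x,e\rangle>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Expectations and Palm expectations are continuous in $f\in L^1$, away from the Palm point, so we may use sharp cut-offs.

Suppose that (1) fails. Given $f$ of level one, let $U(s)$ be the expectation of the test with function $f\,1_{\langle x,e\rangle<s}$. A strip of width $\eta$ contains two relevant points with probability $O(\eta^2)$. Hence
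\[
U(s+\eta)-U(s)=-U(s)\int_{s\leq\langle x,e\rangle<s+\eta}(1-e^{-f})+O(\eta^2).
\]
So $\E F=\exp(-\int(1-e^{-f}))$, and $\xi$ is Poisson.

Suppose that (2) fails. Given $f$ of level $p$, let $e^{-\bar f}$ be the average of $e^{-f}$ over the labels. Let $U(s)$ be the expectation of the test that uses $f$ on $\langle x,e\rangle<s$ and $\bar f$ elsewhere. Now $U(s+\eta)-U(s)=O(\eta^2)$, so $U$ is constant. Thus the points with label in $p\Zh^d$ are distributed as an independent thinning of $\xi$ with retention probability $p^{-d}$. Applying \eqref{eq:scale} $j$ times gives, for $f$ of level one and $\psi=1-e^{-f}$,
\[
\E F=\E\prod_{(x,y,u)\in\xi}\bigl(1-p^{-dj}\psi(x/\mu_p^j,y/\mu_p^{2j})\bigr).
\]
By the variance bound the right side tends to $\exp(-\int\psi)$. Again $\xi$ is Poisson.
\end{proof}

\section{Averaging over sublattices}\label{sec:hecke}

Let $p_1<p_2<2p_1$ be large primes, and put $q=p_1p_2$ and $L=q^{-1}\Zh\times\Zh^{d-1}$. Let $\Xi_N$ and $\Xi$ consist of the points of $\Pi_N$ and $\Pi$ with label in $L$. They have intensity $q$ on $\R^d$. In this section $o(1)$ refers to $q\to\infty$.

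If the label of a point has its components at $p_1$ and $p_2$ in $L$, then the point has a \emph{residue} $\zeta=(\zeta_1,\zeta_2)\in L/qL=\F_{p_1}^d\times\F_{p_2}^d$. A \emph{slice} is a product $\sigma=\sigma_1\times\sigma_2$ of affine hyperplanes. Its preimage in $L$ is carried to $\Zh^d$ by an element of $\ASL_d(\Q_{p_1})\times\ASL_d(\Q_{p_2})$. So the points of $\Xi_N$ with residue in $\sigma$ have the law of $\xi_N$, if we ignore the components of the labels at $p_1$ and $p_2$.

For a test $F$ of level prime to $q$, let $F^\sigma$ be its value on these points. We write $F[\cdot]$, $F[\zeta]$, $F[z]$ and $F[z,w]$ for the averages of $F^\sigma$ over all slices, and over those containing $\zeta$, the residue of $z$, or the residues of both $z$ and $w$. Partial averages are written $F[\sigma_1,\cdot]$ and $F[\sigma_1,\zeta_2]$.

\subsection{Concentration}

\begin{lem}\label{lem:gap}
Let $p=p_i$. Condition $\Pi_N$ on at most two points, whose labels lie in $L$ at $p$ and have distinct residues there. Then the average of $F^\sigma$ over the hyperplanes $\sigma_i$ through these residues, the other hyperplane being fixed, has conditional variance $O(p^{-1/2})$. The constant depends only on $d$.
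\end{lem}

\begin{proof}
The conditional law is the invariant measure on $\mathbf H(\A)/\mathbf H(\Q)$, where $\mathbf H$ is $\ASL_d$, $\SL_d$ or $\ASL_{d-1}$. All but a proportion $O(1/p)$ of the pairs $\sigma_i,\sigma_i'$ are not parallel. For such a pair choose affine coordinates on $L$ at $p$ in which the given labels are among $0,e_1$, and the hyperplanes are $u_2\equiv0$ and $u_3\equiv0$. Consider the group $\SL_{d-1}(\Q_p)$ acting on $u_2,\dots,u_d$. The function $F^\sigma$ is fixed by a maximal compact subgroup, and $F^{\sigma'}$ is its translate by $\operatorname{diag}(p,p^{-1},1,\dots,1)^{\pm1}$.

By Mautner's lemma and strong approximation, this group fixes only the constants in $L^2(\mathbf H(\A)/\mathbf H(\Q))$. For $n\geq3$, in any unitary representation of $\SL_n(\Q_p)$ without fixed vectors, a spherical unit vector has matrix coefficient $O(p^{-1/2})$ at this element \cite{Oh}. This bounds the covariance of $F^\sigma$ and $F^{\sigma'}$, and the lemma follows.
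\end{proof}

Let $F_z$ be a test depending continuously on $z$, and let $K\subset\R^d$ be bounded and open. Lemma \ref{lem:gap} gives, on letting $N\to\infty$,
\begin{equation}\label{eq:conc}
\E\bigl|F[\cdot]-\E F(\xi)\bigr|\ll q^{-1/8},\qquad
\E\,\frac1q\sum_{z\in\Xi\cap K}\bigl|F_z[z]-g(F_z;z)\bigr|\ll q^{-1/8}\Vol K .
\end{equation}

We also need a statement about pairs. Let $k_N(z,w)$ be the expectation of $F_z(\xi_N)$ given $z,w\in\xi_N$. Since third moments are bounded, $k_N$ converges weakly to the density $k(z,w)$ of the measure $\E\sum_{z\neq w\in\xi}F_z(\xi)\delta_{(z,w)}$. For a matrix $D$ indexed by $\Xi\cap K$ put
\[
\|D\|_\square=\sup_{|\alpha_z|,|\alpha'_w|\leq1}q^{-2}\Bigl|\sum_{z,w}\alpha_z\alpha'_wD(z,w)\Bigr| .
\]

\begin{lem}\label{lem:pair}
Let $k'$ be continuous, with values in $[0,1]$, and depend on the labels only modulo a fixed integer prime to $q$. Then
\[
\E\,\|F_z[z,w]-k'(z,w)\|_\square\ll\|k-k'\|_{L^2((K\times\Zh^d)^2)}^{1/2}+q^{-1/8},
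\]
with a constant depending only on $d$ and $\Vol K$.
\end{lem}

\begin{proof}
We first show that $k_N\to k$ in operator norm on $L^2(K\times\Zh^d)$. By cutting into small cells we may assume that the $F_z$ are the translates of a single test. It is then enough to show that the Fourier transforms of $h_N=\chi\,k_N(0,\cdot)$, for a smooth cut-off $\chi$, tend to zero at infinity uniformly in $N$.

The $h_N$ are invariant under a fixed open subgroup of $\SL_d(\Zh)$. They are equicontinuous in $L^1$ under $\SO(Q_0)$ and under linear shears, because these symmetries fix the origin and the Palm second moments are bounded. As a frequency tends to infinity, its orbit under a fixed neighbourhood of the identity in these groups contains more and more $1$-separated points. The $\widehat h_N$ are uniformly Lipschitz and bounded in $L^2$, so the claim follows.

Now work with $\Xi_N$. By Lemma \ref{lem:gap} we may replace $F_z[z,w]$ by $k_N(z,w)$ at a cost $O(q^{-1/8})$. The pairs congruent at $p_1$ or $p_2$ have frequency $O(p_1^{-d})$ and can be ignored, both in the sum and in the kernel. Let $D=k_N-k'$. Apply the mean value formula to the affinely independent quadruples, and the bound $O(q^3)$ to the others. This gives, for the sampled matrix,
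\[
\E\operatorname{tr}\bigl((DD^{\top})^2\bigr)\leq q^4\|D\|_{\mathrm{op}}^2\|D\|_{L^2}^2+O(q^3).
\]
The trace bounds the fourth power of the norm of the matrix. Now let $N\to\infty$.
\end{proof}

The same proofs apply when $K$ depends on the label modulo a fixed integer.

\subsection{There are few false positives}

Let $F,\beta,S_N,J,k$ be as in Lemma \ref{lem:S}. An \emph{$S$-point} is a point of $\Pi_N$ which has a residue, and which lies in $S_N$ when the components of its label at $p_1$ and $p_2$ are replaced by zero. The expected number of $S$-points is $O(q)$. A set of residues is \emph{$\eps$-thin} if it is contained in $\{\zeta_1\in E_1\}\cup\{\zeta_2\in E_2\}$ for some sets with $|E_1|+|E_2|\leq\eps q$.

\begin{lem}\label{lem:false}
With probability $1-o(1)$, uniformly in $N$, the set of residues $\zeta$ which satisfy $|F[\zeta]-\E F|>\beta$ and are not the residue of an $S$-point is $o(1)$-thin.
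\end{lem}

\begin{proof}
If $G$ is a function on the affine hyperplanes of $\F_p^d$ with values in $[0,1]$, then
\begin{equation}\label{eq:radon}
\sum_{\zeta\in\F_p^d}|G[\zeta]-G[\cdot]|^2\leq p,
\end{equation}
because the contributions of different parallel classes are orthogonal.

Call $\sigma_1$ \emph{bad} if $|F[\sigma_1,\cdot]-\E F|>\beta/4$. By Lemma \ref{lem:gap}, with probability $1-o(1)$ the proportion of bad $\sigma_1$ is at most $\beta/16$. Let $E_1$ be the set of $\zeta_1$ for which a proportion at least $\beta/8$ of the hyperplanes through $\zeta_1$ are bad. Then $|E_1|\ll p_1$ by \eqref{eq:radon}.

Call $(\sigma_1,\zeta_2)$ a \emph{spike} if $\sigma_1$ is not bad and $|F[\sigma_1,\zeta_2]-\E F|>\beta/2$. By \eqref{eq:radon}, each $\sigma_1$ has $O(p_2)$ spikes. Let $\varphi$ be the indicator of the event that $(\sigma_1,\zeta_2)$ is a spike and no $S$-point has its residue in $\sigma_1\times\{\zeta_2\}$. It is a function of the affine lattice formed by the points of $\Xi_N$ with residue in $\sigma_1\times\{\zeta_2\}$. We check the hypotheses of Lemma \ref{lem:rare} with $\rho\asymp p_2^{1-d}$ and $s\asymp p_2^{-1/2}$.

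Translating this affine lattice by a $p_2$-torsion point of its torus only changes $\zeta_2$. So the mean of $\varphi$ over the torus is $O(p_2^{1-d})$, and its mean over a coset of a subtorus of codimension one is $O(p_2^{2-d})$.

Next condition on a point $w\in\Pi_N$. Suppose first that the $p_2$-component of its label does not lie in the class $\zeta_2$. The elements of $\ASL_d(\Q_{p_2})$ which fix this component and preserve $L$ move $\zeta_2$ through at least $p_2^d-1$ classes. So a spike has conditional probability $O(p_2^{1-d})$. Suppose now that the component lies in $\zeta_2$. If $w$ is an $S$-point with residue in $\sigma_1\times\{\zeta_2\}$, then $\varphi=0$. Otherwise, as $p_1\nmid J$, the conditional mean of $F[\sigma_1,\zeta_2]$ is within $\beta/4$ of $\E F$. Then a spike has conditional probability $O(p_2^{-1/2})$ by Lemma \ref{lem:gap}.

Let $E_2$ be the set of $\zeta_2$ for which the mean of $\varphi$ over all $\sigma_1$ is at least $\beta/(4p_1)$. By Lemma \ref{lem:rare},
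\[
\E|E_2|\ll p_2^d\,p_1^2\bigl(\rho^2+o(\rho/p_1)\bigr)=o(q).
\]
The expected number of pairs of $S$-points with the same residue at $p_2$ is $O(q^2p_2^{-d})=o(1)$, so we may assume that there are none. Let $\zeta$ be as in the statement, with $\zeta_1\notin E_1$. Among the $\sigma_1$ through $\zeta_1$, a proportion at least $\beta/2$ satisfy $|F[\sigma_1,\zeta_2]-\E F|>\beta/2$. A proportion at most $\beta/8$ are bad, and a proportion at most $1/p_1$ contain an $S$-point with second residue $\zeta_2$. So $\varphi=1$ for a proportion at least $\beta/4$ of them, and $\zeta_2\in E_2$.
\end{proof}

An $S$-point might be far from the origin, or have a non-integral label. Both possibilities are removed by rescaling the test. Let $\ell_1,\dots,\ell_k$ be primes with $\ell_{i+1}\geq4\ell_i$. Put $\ell=\ell_1\cdots\ell_k$ and $F_i=F\circ a_{J\ell_i}$. Then $F_i$ is a test of level $J\ell_i$, with the same mean and the same Palm expectation at $0$ as $F$.

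\begin{prop}\label{prop:detect}
There is a compact set $K_0\subset\R^d$ such that, with probability $1-o(1)$, the process $\Xi$ has the following property. Outside an $o(1)$-thin set, every $\zeta$ with $|F_i[\zeta]-\E F|>2\beta$ for all $i$ is the residue of a point of $\Xi\cap K_0$ whose label is $0$ modulo $\ell$.
\end{prop}

\begin{proof}
The property is closed, so it is enough to work with $\Pi_N$ for large $N$. Apply Lemma \ref{lem:false} to $a_{J\ell_1}\Pi_N$. Outside a thin set, $\zeta$ is the residue of a point $w\in\Pi_N$ which lies in a deterministic set of measure $O(q)$. By Lemma \ref{lem:gap}, for all but $o(q)$ of these points each $F_i[w]$ is within $\beta$ of its conditional mean. For such $w$ we get $a_{J\ell_i}w\in S_N$ for all $i$, ignoring the components at $p_1$ and $p_2$. So the label of $w$ lies in $\ell_i\Zh^d$ away from $q$. Also, two of the points $a_{J\ell_i}w$ have real parts at distance at most one. As $\mu_{J\ell_{i+1}}\geq2\mu_{J\ell_i}$, the real part of $w$ is bounded.
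\end{proof}

\section{Rigidity}\label{sec:rigid}

\subsection{Choice of constants}

The following choices are made in order, and none depends on $q$.

By Lemma \ref{lem:tests}(1) and compactness, there are $\beta,c_0>0$ and a finite family $\mathcal F$ of tests of level one with two properties. Each $F\in\mathcal F$ has $|g(F;0)-\E F|\geq8\beta$. For every unit vector $e$, some $F\in\mathcal F$ is supported in $\langle x,e\rangle\leq-c_0$. Choose $J$ and $k$ that work in Lemma \ref{lem:S} for all $F\in\mathcal F$.

For $F\in\mathcal F$ the function $y\mapsto g(F;(0,y,0))$ is not constant. Let $F^\flat$ be a vertical translate of $F$ for which its derivative at $y=0$ is not zero. Write $\partial_w$ for the derivative with respect to the height of the point $w$. Let $\kappa$ be the density of the measure $\E\sum_w(\partial_wF^\flat)\delta_w$ under the Palm law at $0$. It is bounded and compactly supported on $\R^d\times\Zh^d$, and $\int\kappa\neq0$. By the Riemann--Lebesgue lemma there is $M_0$ such that, for each of these $\kappa$,
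\begin{equation}\label{eq:M0}
\int_{\R^d}\Bigl|\int_{\Zh^d}\kappa(x,y,u)\chi(u)\,du\Bigr|\,dx\,dy\leq\frac12\Bigl|\int\kappa\Bigr|
\end{equation}
for all characters $\chi$ that are nontrivial on $M_0\Zh^d$. Put $M_1=JM_0$.

Let $p$ be prime and $rp\mid M_1$. Take the tests of Lemma \ref{lem:tests}(2) for finitely many $e$, apply $\SL_d(\F_p)$ to their labels, compose with $a_r$, and take all label translates. This gives a finite family of \emph{label tests}, supported in $c_1\leq|x|\leq R_1$ say. For every unit vector $e$ it has a subfamily with the following properties. The Palm expectations at $(0,0,u)$ distinguish any two labels that agree modulo $r$ but not modulo $rp$. The tests read labels modulo $rp$ only in $\langle x,e\rangle\leq-c_1$, and modulo $r$ elsewhere.

Put $R_2=M_1(R_1+1)$. Choose the primes $\ell_i\nmid M_1$ so large that $c_0\mu_{J\ell_1}\geq2R_2+2$, and put $M=\ell M_1$.

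Let $B_R$ be the open ball of radius $R$ in $\R^m$. Whenever a test is centred at $x$, we use the direction $e=x/|x|$, or any $e$ if $x=0$. If $R$ is large, then $F^\flat$ centred in $B_R$ is supported well inside $B_R$. So is $F_i$ centred in $B_{R+R_2}$, and so is the part of a label test that reads labels modulo $rp$, when it is centred in $B_{R+c_1/2}$.

Let $W_R$ be the space of bounded continuous functions $c$ on $B_R\times(\Z/M)^d$ such that the law of $\xi$ over $B_R$ is invariant under $y\mapsto y+tc(x,u)$ for all $t$.

\begin{lem}\label{lem:W}
For large $R$ the space $W=W_R$ does not depend on $R$. It is finite-dimensional, consists of polynomials in $x$, contains $V$, and is invariant under translations and under $\SO(Q_0)$.
\end{lem}

\begin{proof}
Differentiating the invariance of the Palm expectation of $F^\flat$ gives
\begin{equation}\label{eq:harm}
\int\kappa(w)\bigl(c(z+w)-c(z)\bigr)\,dw=0
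\end{equation}
for $c\in W_R$ and $z$ over $B_R$. So $W_R$ is fixed pointwise by a compact operator, and it has finite dimension.

If $c\in W_{R+1}$, then its small translates lie in $W_R$. Hence so do its mollifications and all their derivatives. Each mollification therefore satisfies a linear differential equation with constant coefficients in each variable. It follows that $c$ is an exponential polynomial on $B_R$, and by translation on $B_{R+1}$. Its images under elements of $\SO(Q_0)$ near the identity also lie in $W_R$, so all its exponents vanish. The spaces $W_R$ now form a decreasing family of finite-dimensional spaces of polynomials, and they stabilise. The rest is clear.
\end{proof}

Fix such an $R$ and put $B=B_R$. The law of all of $\xi$ is invariant under shears by $W$. We write $\phi(z)=\phi(x,u)$, and we give $W$ the supremum norm over $B$.

\subsection{Continuation}

Let $\Xi,\Xi'$ be two configurations. For a point $z$ of one of them, let $\dist_H(z)$ be the minimum of $H|x-x'|+|y-y'|$ over the points $z'$ of the other which have the same residue and the same label modulo $M$. Put
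\[
\Delta_H(\Xi,\Xi')=\frac1{qH}\sum_z\min(1,\dist_H(z)),
\]
where $z$ runs over the points of both configurations in $B\times[-H,H]$.

\begin{prop}\label{prop:cont}
There are constants $\theta>1$, $\tau_0>0$, $C_0$, numbers $\eps_q\to0$ and $H_0(q)$, and events $\mathcal G_q$ of probability tending to one, with the following property. Let $\Xi,\Xi'\in\mathcal G_q$, let $H\geq H_0(q)$ be a power of $\theta$, and suppose that $\Delta_H\leq\tau_0$. Then all but $\eps_qqH$ of the points in $B\times[-\theta H,\theta H]$ satisfy $\dist_H(z)\leq C_0(\Delta_H+\eps_q)$.
\end{prop}

\begin{proof}
\emph{The event $\mathcal G_q$.} Fix $q$ and let $H\to\infty$ through the powers of $\theta$, which is chosen below. Only points with $x=O(1)$ and $y=O(H)$ will matter. Almost surely the following hold.
\begin{enumerate}
\item[(a)] The points $(x,y/H,u)$, weighted by $1/H$, equidistribute in $\R^d\times L$.
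\item[(b)] All but $o(H)$ points $z$ satisfy $\sum_w\min\bigl(1,(H|x_w-x_z|)^{-1}\bigr)\ll q^{1-d}$, where $w\neq z$ runs over the points with the same residue as $z$.
\end{enumerate}
Indeed, put $\gamma=1/(4m)$. By Chebyshev's inequality and the Borel--Cantelli lemma, (a) holds, and each residue has $O(1)$ times its expected number of points over each cube of side $H^{-\gamma}$. The pairs with $|x_w-x_z|\leq H^{-\gamma}$ contribute $O_q(H^{1-\gamma(m-1)})$ in total, on average. This gives (b). Points satisfying the bound in (b) will be called \emph{isolated}.

Next, the errors in \eqref{eq:conc} and Proposition \ref{prop:detect}, computed for $\Xi-\phi$, are stationary functions of $\phi\in V$. So is the indicator that two points in a given bounded set share a residue at $p_1$ or $p_2$; it has mean $O(q^2p_1^{-d})$. We use finitely many such functions, and their means tend to zero as $q\to\infty$. By the ergodic theorem and Egorov's theorem we can choose $\mathcal G_q$ and $H_0(q)$ so that their averages over $\|\phi\|\ll H$ are $o(1)$ as $q\to\infty$, and so that (a) and (b) hold uniformly. In the rest of the proof, \emph{most} points means all but $o(qH)$.

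\emph{Pencils.} Let $z\in\Xi$ have $|x_z|<R+R_2$ and $|y_z|\leq\theta H$. All our tests centred at or very near $x_z$ are supported where $c\leq|x-x_z|\leq C$, for some constants $c$ and $C$. Put $\phi_z(x)=y_z(1-|x-x_z|^2/C^2)$ and
\[
\mathcal P_z=\{\phi\in V:\ \|\phi-\phi_z\|\leq c'H,\ |\phi(x_z)-y_z|\leq c'\}.
\]
If $\theta-1$ and $c'$ are small, then $|\phi|\leq(1-c')H$ on these supports for all $\phi\in\mathcal P_z$. So the tests applied to $\Xi-\phi$ or $\Xi'-\phi$ see only points with $|y|<H$. A given point $w$ lies within bounded distance of the graph of $\phi$ for a proportion
\begin{equation}\label{eq:slab}
O\bigl(\min(1,(H|x_w-x_z|)^{-1})\bigr)
\end{equation}
of $\mathcal P_z$. By Fubini's theorem, for most $z$ the stationary errors attached to $z$ have mean $o(1)$ over $\mathcal P_z$.

Let $\zeta$ be the residue of $z$, and let $G$ be one of these tests which is supported over $B$. A point $w$ lies in a proportion at most $1/q$ of the slices through $\zeta$, unless it is congruent to $z$ at $p_1$ or $p_2$. By (a), the congruent points contribute $O(p_1^{1-d})$ below. By (b), the pairing of points with $\dist_H<1$ is a bijection outside $o(H)$ points. So \eqref{eq:slab} gives, for every $z$,
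\begin{equation}\label{eq:compare}
\frac1{\Vol\mathcal P_z}\int_{\mathcal P_z}\bigl|G[\zeta](\Xi-\phi)-G[\zeta](\Xi'-\phi)\bigr|\,d\phi\ll\Delta_H+o(1).
\end{equation}

\emph{Finding a partner.} Translate $F_1,\dots,F_k$ to the label of $z$ and to the nearest point to $x_z$ in a fixed fine net. By \eqref{eq:conc} and \eqref{eq:compare}, if $\tau_0$ is small, then for most $z$ and for $95\%$ of $\phi\in\mathcal P_z$ all the averages $F_i[\zeta](\Xi'-\phi)$ differ from $\E F$ by more than $2\beta$. For all but a proportion $o(1)$ of $\phi$, the points of $\Xi$ near the graph of $\phi$ have distinct residues at both primes. A thin set then contains the residues of only $o(q)$ of them.

Now apply Proposition \ref{prop:detect}. For most $z$ and for $90\%$ of $\phi\in\mathcal P_z$, there is an isolated point of $\Xi'$ within bounded distance of the graph, with residue $\zeta$ and with the label of $z$ modulo $\ell$. Among the points that occur in this way, let $z'$ minimise $|x_{z'}-x_z|$. Any other such point $w$ has $|x_w-x_z|\geq|x_w-x_{z'}|/2$. By \eqref{eq:slab} and the isolation of $z'$, the others account for a proportion $O(q^{1-d})$ of $\mathcal P_z$. Hence
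\[
\delta_z(\phi)=(y_{z'}-\phi(z'))-(y_z-\phi(z))
\]
is bounded on $80\%$ of $\mathcal P_z$. It is an affine function of $\phi$, so $H|x_{z'}-x_z|+|y_{z'}-y_z|\ll1$. The map $z\mapsto z'$ is injective on isolated points.

\emph{The size of the displacement.} Put
\[
\Gamma(s)=\sum_{v\bmod J\ell_1}|g(F_1;(0,s,v))-\E F| .
\]
This function is Lipschitz, positive at $0$, and tends to zero at infinity. So, for $Y$ large, $\int_{-Y}^Y|\Gamma(s+\delta)-\Gamma(s)|\,ds\gg|\delta|$ for all $\delta$ in a given bounded range. Form the same sum with averages over the slices through $\zeta$ in place of Palm expectations. By \eqref{eq:conc}, in $\Xi-\phi$ we obtain $\Gamma(s)$ and in $\Xi'-\phi$ we obtain $\Gamma(s+\delta_z(\phi))$, up to errors of mean $o(1)$ for most $z$. The label of $z'$ plays no part, because we sum over $v$. By \eqref{eq:compare} the mean of $|\delta_z|$ over $\mathcal P_z$ is $O(\Delta_H)+o(1)$. Hence so is $H|x_{z'}-x_z|+|y_{z'}-y_z|$. The same argument applies with $\Xi$ and $\Xi'$ exchanged.

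\emph{Labels.} Most points over $B_{R+R_2}$ now have a partner with the same label modulo $\ell$. Suppose that most partners agree modulo $r$ over $B_{R'+R_1+1}$ up to height $\theta H$, and modulo $rp$ over $B_{R'}$ up to height $H$, where $R'\geq R$ and $rp\mid M_1$. Then \eqref{eq:compare} holds for the label tests centred in $B_{R'+c_1/2}$. By \eqref{eq:conc}, for most $z$ the Palm expectations of these tests at the labels of $z$ and $z'$ differ by $O(\tau_0)+o(1)$. So, if $\tau_0$ is small, most partners agree modulo $rp$ over $B_{R'+c_1/2}$ up to height $\theta H$.

We start from $R'=R$, where the hypothesis gives agreement modulo $M$, and repeat. Each prime factor of $M_1$ takes a bounded number of steps and costs at most $R_1+1$ in radius. By the choice of $R_2$, we end with agreement modulo $M$ over $B$.
\end{proof}

\subsection{The displacement near one graph}

Fix $\tau=\tau_q\to0$ with $\tau\geq q^{-1/100}$ and $\eps_q=o(\tau)$. Fix a countable family of tests of level $M$ whose functions $f$ are $C^1$-dense, and which contains the images of each $F^\flat$ under rational linear shears. Call a sequence of configurations, indexed by $q\to\infty$, \emph{typical} if the following hold on every ball of integer radius and for every test $F$ of the family.
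\begin{enumerate}
\item[(T1)] The points, weighted by $1/q$, equidistribute in $\R^d\times\Zh^d$. Eventually they have distinct residues at both primes.
\item[(T2)] The two errors in \eqref{eq:conc} are $o(\tau)$, both for $F_z=F$ and for $F_z$ the translate of $F$ to $z$. The mean square number of points in a slice through $z$, averaged over $z$, is $o(1/\tau)$.
\item[(T3)] For $F_z$ the translate of $F$ to $z$, and for all $k'$ in a countable dense set, $\limsup\|F_z[z,w]-k'\|_\square\leq\|k-k'\|_{L^1}$.
\end{enumerate}
Each of these countably many conditions holds in probability for $\Xi-\phi$, uniformly in $\phi\in W$. To see this, apply \eqref{eq:conc} and Lemma \ref{lem:pair} to the sheared tests. The bounds there depend only on volumes, and the limiting expectations are unchanged because $\xi$ is $W$-invariant. Hence there are sets $\mathcal T_q$ such that every sequence taken from them is typical, and
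\[
\inf_{\phi\in W}\mathbb P(\Xi-\phi\in\mathcal T_q)\geq1-\eta_q^2,\qquad\eta_q\to0 .
\]

\begin{lem}\label{lem:local}
Let $\Xi,\Xi'$ be typical sequences. Suppose that a partial bijection between them preserves residues and labels modulo $M$, and omits $o(\tau q)$ points of each bounded part of $B\times\R$. Suppose that it moves $x$ by $o(\tau)$ and $y$ by $\tau\delta_z$, with $\delta_z$ uniformly bounded. Then, along a subsequence, there is $c\in W$ such that
\[
\frac1q\sum_{z\in\Xi\cap(B\times[-1,1])}|\delta_z-c(z)|\to0 .
\]
\end{lem}

\begin{proof}
Pass to a subsequence along which the weights $\delta_z/q$ converge weakly to a bounded density $c(x,y,u)$. Let $F_z$ be $F^\flat$ centred at $z$. By (T2), $F_z[z]$ in $\Xi$ and $F_{z'}[z']$ in $\Xi'$ differ by $o(\tau)$ in mean. Expand the difference by Taylor's formula. The second-order terms and the omitted points contribute $o(\tau)$, by (T1) and (T2). So
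\[
\frac1q\sum_w\partial_yf_z(w)\,F_z[z,w]\,(\delta_w-\delta_z)\to0\qquad\text{in mean over }z .
\]
By (T3) this says that $\delta_z\int\kappa-\int\kappa(w)c(z+w)\,dw\to0$ in mean. The last integral is continuous in $z$. Hence $c$ is continuous, it satisfies \eqref{eq:harm}, and $\delta_z-c(z)\to0$ in mean.

The same argument gives \eqref{eq:harm} with $\kappa(x,y-\langle b,x\rangle,u)$ in place of $\kappa$, for rational and hence for all $b$. The average of this kernel over a large ball of $b$ is almost invariant in $L^1$ under a given vertical translation, because $x\neq0$ on its support. So $c$ does not depend on $y$. Taking Fourier coefficients in $u$ and using \eqref{eq:M0}, we see that $c$ depends on $u$ only modulo $M_0$.

Finally, let $F$ be a test of the family that is supported over $B$. By (T2), $F[\cdot]$ is the same for $\Xi$ and $\Xi'$ up to $o(\tau)$. Taylor's formula and (T2) give $\int c\,\partial_yf\,g(F;\cdot)=0$, that is,
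\[
\E\sum_{z\in\xi}c(z)\,\partial_zF=0 .
\]
By approximation this holds for the functions $f(x,y+tc(x,u),u)$. So the Laplace functional of $\xi$ over $B$ is unchanged by the shears $tc$, and $c\in W$.
\end{proof}

\subsection{The displacement at large scale}

Let $U$ be $V$ or $W$. Say that $H$ is \emph{$U$-regular} for $\Xi$ if $\Xi-\phi\in\mathcal T_q$ for all but a proportion $\eta_q$ of the $\phi\in U$ with $\|\phi\|\leq3H$. By the ergodic theorem we may assume that every $H\geq H_0(q)$ is $V$-regular on $\mathcal G_q$. By Markov's inequality a given $H$ is $W$-regular with probability at least $1-\eta_q$.

Let $\mathfrak L$ be the space of operators $\phi\mapsto b\phi-\langle a,\nabla\phi\rangle$ that map $W$ to itself, where $b$ and $a$ are functions of $(x,u)$. Applying such an operator to $1,x_1,\dots,x_m$ shows that $b$ and $a$ are polynomials in $x$, and that they are determined by the action on $W$.

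Consider a sequence with $q\to\infty$, $\Xi\in\mathcal G_q$, and $H\geq H_0(q)$ a $U$-regular power of $\theta$. A \emph{field} assigns uniformly bounded vectors $r_z=(\nu_z,a_z)\in\R\times\R^m$ to the points of $\Xi$ in $B\times[-4H,4H]$. Put
\[
r_z(\phi)=\nu_z-\frac1H\langle a_z,\nabla\phi(z)\rangle,\qquad\|r\|^2=\frac1{qH}\sum_{|y_z|\leq H}|r_z|^2 .
\]
Write $z\sim\phi$ if $x_z\in B$ and $|y_z-\phi(z)|\leq1$. A field is \emph{admissible} if, for all but a proportion $o(1)$ of the $\phi\in U$ with $\|\phi\|\leq3H$, there is $c_\phi\in W$ with $q^{-1}\sum_{z\sim\phi}|r_z(\phi)-c_\phi(z)|=o(1)$. Differences of admissible fields are admissible. So are the \emph{standard} fields
\[
r_z=\bigl(c(z)+b(z)y_z/H,\ a(z)\bigr),\qquad c\in W,\quad(b,a)\in\mathfrak L .
\]

\begin{lem}\label{lem:global}
\begin{enumerate}
\item Given a bound for the fields and $\eps>0$, there are $\eps'>0$ and finitely many continuous functions $h_i$ with the following property. If $r$ is admissible and $|(qH)^{-1}\sum_z\langle r_z,h_i(x_z,y_z/H,u_z)\rangle|\leq\eps'$ for all $i$, then $\limsup\|r\|\leq\eps$.
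\item If $U=W$, then for every admissible $r$ there is, along a subsequence, a standard field $r'$ with $\|r-r'\|\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Average over $\phi\in U$ with a continuous weight, a function of $\phi/H$, which is positive exactly on $\|\phi\|<3H$. Then $\|r\|^2$ is at most a constant times the average of $q^{-1}\sum_{z\sim\phi}r_z(\phi)^2$. Let $\mathcal K$ be the reproducing kernel of $W$ in $L^2(B\times(\Z/M)^d)$. For all but a proportion $o(1)$ of $\phi$, admissibility and (T1) give
\[
\frac1q\sum_{z\sim\phi}r_z(\phi)^2=\frac1{2q^2}\sum_{z,w\sim\phi}\mathcal K(z,w)r_z(\phi)r_w(\phi)+o(1).
\]
At a cost $O(\rho^m)$ we may insert a continuous cut-off to $|x_z-x_w|\geq\rho$. The exceptional $\phi$ contribute $o(1)$ to the averages of both sides. This is because, by (a) and (T1), the other $\phi$ already account for the expected number of points and of separated pairs.

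For a separated pair, $H^2$ times the average of $1_{z,w\sim\phi}\,r_z(\phi)r_w(\phi)$ is a bilinear form in $r_z$ and $r_w$. Its coefficients converge uniformly to continuous functions of the two triples $(x,y/H,u)$, which vanish unless $|y/H|<3$. Approximating these functions by finite sums of products gives (1).

(2) Along a subsequence, $r$ has a weak limit $(\nu,a)(x,y,u)$, and $\phi\mapsto c_{H\phi}$ has a weak limit $\mathsf c(\phi)\in W$ on $\|\phi\|<3$. For almost all $\phi$ and $z=(x,u)$,
\begin{equation}\label{eq:fe}
\mathsf c(\phi)(z)=\nu(x,\phi(z),u)-\langle a(x,\phi(z),u),\nabla\phi(z)\rangle .
\end{equation}
Mollifying in $\phi$ preserves the form of the right side, so we may differentiate. At any $\phi$ we get $D^2\mathsf c(\alpha,\alpha)=\alpha\cdot D_0\alpha$, where $D_0\alpha=b_0\alpha+\langle a_0,\nabla\alpha\rangle$ for some functions $b_0,a_0$ of $z$. The left side lies in $W$ for all $\alpha\in W$. Polarising at $(1,1)$ and $(1,x_i)$ shows that $b_0$ and $a_0$ are polynomials.

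Fix $u$. If $\alpha(\cdot,u)$ has the largest degree that occurs in $W$ at $u$, then $D_0\alpha(\cdot,u)$ must be constant. Such $\alpha$ are dense, so $D_0\alpha(\cdot,u)$ is constant for all $\alpha\in W$. Taking $\alpha=1,x_i,x_i^2$ gives $D_0=0$. Thus $\mathsf c$ is affine. By \eqref{eq:fe} its linear part lies in $\mathfrak L$, and $(\nu,a)$ agrees with a standard field $r'$ on $|y|<3$. Now apply (1) to $r-r'$.
\end{proof}

\begin{prop}\label{prop:cover}
There is a constant $C_1$, and for each power $K>1$ of $\theta$ a constant $C(K)$, such that the following holds for large $q$ and all powers $H\geq KH_0(q)$ of $\theta$. Every set $\mathcal A\subset\mathcal G_q$ of $\Delta_{H/K}$-diameter at most $\tau$ is a union of at most $C(K)$ sets of $\Delta_H$-diameter at most $\tau$. If $H$ is $W$-regular for every member of $\mathcal A$, then $C_1K^{\dim\mathfrak L}$ sets suffice.
\end{prop}

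\begin{proof}
Fix $\Xi\in\mathcal A$ and let $\Xi'\in\mathcal A$. Apply Proposition \ref{prop:cont} $O(\log(4K))$ times. All but $o(\tau qH)$ of the points in $B\times[-4H,4H]$ then have a unique partner at distance $O_K(\tau)$. Put
\[
r_z=\tau^{-1}\bigl(y_{z'}-y_z,\ H(x_{z'}-x_z)\bigr),
\]
and put $r_z=0$ at the other points. Then $\delta_z(\phi)=\tau r_z(\phi)+o(\tau)$. Lemma \ref{lem:local}, applied to $\Xi-\phi$ and $\Xi'-\phi$, shows that $r$ is admissible whenever $H$ is $U$-regular for both configurations.

There is a constant $\eps>0$, independent of $K$, such that two members of $\mathcal A$ whose fields satisfy $\|r-\tilde r\|\leq\eps$ have $\Delta_H\leq\tau$ for large $q$. So the first claim follows from Lemma \ref{lem:global}(1) with $U=V$.

In the $W$-regular case, $r$ is within $o(1)$ of a standard field, by Lemma \ref{lem:global}(2). The hypothesis $\Delta_{H/K}\leq\tau$, together with (a), bounds the mean of $|c+by/H|+|a|/K$ over $B\times[-H/K,H/K]$ by a constant independent of $K$. Hence $\|c\|\ll1$ and $\|(b,a)\|\ll K$. This set of parameters is covered by $O(K^{\dim\mathfrak L})$ balls of any fixed radius.
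\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

Let $D=\dim W$.

\begin{lem}\label{lem:small}
For large $q$, a subset of $\mathcal G_q$ of $\Delta_H$-diameter at most $\tau$ has probability $O_q(H^{-mD})$.
\end{lem}

\begin{proof}
Choose small cubes $U_1,\dots,U_D\subset B$, each with a prescribed label modulo $M$, such that the evaluations at any points near $U_1,\dots,U_D$ form a basis of $W^*$, uniformly. Let $A_i$ be a small box near $U_i$, with the prescribed label, and let $J_i$ be an interval of length two. We claim that
\begin{equation}\label{eq:indep}
\mathbb P(\xi\text{ meets every }A_i\times J_i)\ll\prod_i\Vol A_i .
\end{equation}
By invariance, the left side is the expected proportion of the $\phi\in W$ with $\|\phi\|\leq Y$ for which $\xi-\phi$ meets all these sets. Each $D$-tuple of points accounts for a bounded volume of $\phi$. So this proportion is at most one, and it is $O(\prod_iY^{-1}n_i)$, where $n_i$ counts the points over $A_i$ of height $O(Y)$. As $Y\to\infty$, $n_i/Y$ converges in probability to a number which is $O(\Vol A_i)$. This proves \eqref{eq:indep}.

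Fix $\Xi$ in the set and let $\Xi'$ be any other member. At most $\tau qH$ points have $\dist_H\geq1$, so some slice $\sigma$ contains at most $\tau H$ of them. By (a), $\sigma$ contains $\asymp H^D$ tuples of points of $\Xi$ in $\prod_i(U_i\times[-H,H])$. For at least half of these tuples all entries have $\dist_H<1$. Now let $\Xi'$ be random. Its slice $\sigma$ has the law of $\xi$, so by \eqref{eq:indep} a given tuple has this property with probability $O(H^{-mD})$. Apply Markov's inequality and sum over $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
Choose a power $K\geq8C_1$ of $\theta$, and then a large $q$ with $C(K)^{4\eta_q}\leq2$. Let $H_j=H_0K^j$, where $H_0\geq H_0(q)$ is a power of $\theta$. By tightness, a subset of $\mathcal G_q$ of probability at least $3/4$ is a union of finitely many sets of $\Delta_{H_0}$-diameter at most $\tau$.

Given $n$, discard the configurations for which more than $4\eta_qn$ of $H_1,\dots,H_n$ fail to be $W$-regular. A set of probability at least $1/2$ remains. Split it into at most $2^n$ parts according to which $H_j$ are $W$-regular, and apply Proposition \ref{prop:cover} $n$ times to each part. We obtain a cover by
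\[
O_q\bigl(2^n\,C(K)^{4\eta_qn}\,(C_1K^{\dim\mathfrak L})^n\bigr)=O_q\bigl(2^{-n}K^{(\dim\mathfrak L+1)n}\bigr)
\]
sets of $\Delta_{H_n}$-diameter at most $\tau$. By Lemma \ref{lem:small} each has probability $O_q(K^{-mDn})$. By Lemma \ref{lem:lie}, $\dim\mathfrak L+1\leq mD$. So $1/2\ll_q2^{-n}$ for all $n$, which is absurd. Hence every subsequential limit is Poisson.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ham}]
Put $N=T^d\delta^{d+1}$. It is enough to treat a small closed patch of directions. After permuting coordinates, $\nabla h(\omega)$ is proportional to $(\mathsf n(\omega),1)$, and $\omega\mapsto\mathsf n(\omega)$ is a diffeomorphism onto its image, by the curvature hypothesis. Let $p$ be uniformly distributed over the vectors with direction $\omega$ in the patch and $\eps T\leq r=h(p)\leq T$.

Choose isomorphisms $A_\omega:\R^m\to\nabla h(\omega)^\perp$, smooth in $\omega$, that pull the Hessian of $h$ at $p/r$ back to $-2Q_0$ for a fixed nondegenerate form $Q_0$. In the coordinates $v=p+r\delta A_\omega x+\delta^2tp$ we have, for bounded $(x,t)$,
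\[
h(v)=r\bigl(1+\delta^2(t-Q_0(x))+O(\delta^3)\bigr).
\]
The set $\Z^d+a$ becomes an affine lattice $\Lambda_p$ of covolume $1/N'$, with $N'\asymp_\eps N$. Up to $o(1)$, the cone becomes a cylinder over an ellipsoid $D_\omega\subset\R^m$. If $\kappa_d$ is small then $N\delta\to0$, and so
\begin{equation}\label{eq:unfold}
\lambda(v)-\lambda(p)=\Vol(D_\omega)\,y+o(1),\qquad y=N'(t-Q_0(x)),
\end{equation}
whenever either side is bounded.

We claim that the points $(x,y)$ converge to a Poisson process independent of $\omega$. Rescaled to covolume one, the linear part of $\Lambda_p$ is $b_\omega\,\mathsf a\,\mathsf u(\mathsf n(\omega))\Z^d$. Here $\mathsf u(\mathsf n)$ adds $\sum_{i<d}\mathsf n_iv_i$ to the last coordinate, $\mathsf a=\delta^{1/d}\operatorname{diag}(1,\dots,1,\delta^{-1})$, and $b_\omega$ is bounded and Lipschitz in $\omega$.

Let $F$ be a test of level one. Multiply it by a smooth cut-off to the lattices with no nonzero vector shorter than $1/N$. This gives a function $\Phi$ of the rescaled affine lattice and of $\log N'$, whose derivatives of any fixed order are $N^{O(1)}$. As $p$ moves through a unit cube, it covers $\R^d/\Z^d$ uniformly, while the linear part moves by $O(1/(T\delta))=O(T^{-1/(d+1)})$. So we may replace $\Phi$ by its average $\bar\Phi$ over translations. A smooth partition of unity of mesh $N^{-C}$ lets us freeze $b_\omega$ and $N'$. By \cite{KM} there are $c,l>0$ such that, for smooth $\psi$ supported in a fixed ball,
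\[
\int\psi(\mathsf n)\,\bar\Phi(b\,\mathsf a\,\mathsf u(\mathsf n)\Z^d)\,d\mathsf n=\int\psi\int\bar\Phi+O\bigl(\delta^c\|\psi\|_{C^l}\|\bar\Phi\|_{C^l}\bigr).
\]
The total error is $N^{O(1)}T^{-c'}$, with exponents depending only on $d$. It tends to zero if $\kappa_d$ is small. The case $F=1$ shows that the cut-off is harmless. The claim now follows from Theorem \ref{thm:lattice}. By \eqref{eq:unfold}, $\{\lambda_j-\lambda(p)\}$ converges to the Poisson process of intensity one on $\R$.

Given $\omega$, the number $\lambda(p)$ is uniformly distributed on an interval. The truncated cone is comparable to a convex body of inradius $\gg T\delta\to\infty$, so it contains asymptotically as many lattice points as its volume. The mean number of $\lambda_j$ in $[\lambda(p),\lambda(p)+Y]$ therefore tends to $Y$, and these counts are uniformly integrable.

Let $Z_Y$ be $1/Y$ times the number of $\lambda_j$ in this interval whose next $n-1$ gaps lie in $I_1,\dots,I_{n-1}$. By the law of large numbers for the Poisson process,
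\[
\lim_{Y\to\infty}\ \lim_{T\to\infty}\ \E\Bigl|Z_Y-\prod_i\int_{I_i}e^{-s}\,ds\Bigr|=0 .
\]
The proportion $P^n$ differs from $\E(Z_Y\mid\omega)$ by $O(\eps^d)+o(1)$. Apply Jensen's inequality and let $\eps\to0$.
\end{proof}

\section{Moment and dimension estimates}\label{sec:aux}

\subsection{Rare events}

Write an affine lattice as $\Lambda+c$, with $\Lambda$ linear and $c\in\R^d/\Lambda$. Let $T_p\varphi$ be the average of $\varphi$ over all affine sublattices of prime index $p$.

\begin{lem}\label{lem:rare}
Let $\varphi$ be an indicator function on the affine lattices of a given covolume, and let $\rho\leq s$. Suppose that, for every $\Lambda$, the mean of $\varphi(\Lambda+c)$ over $c$ is at most $\rho$, and its mean over each coset of a subtorus of codimension one is at most $s$. Suppose also that its Palm expectation at every point of $\A^d$ is at most $s$. Then
\[
\E(T_p\varphi)^2\ll\rho^2+p^{-1}\rho\,(\rho^{1/4}+s^{1/2}+p^{-1/2}).
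\]
\end{lem}

\begin{proof}
Normalise the covolume to be one. Write $\varphi(\Lambda+c)=\sum_{\eta\in\Lambda^*}a(\Lambda,\eta)e^{2\pi i\langle\eta,c\rangle}$. For $j\geq1$ let $\bar a(\eta,j)$ be the mean of $a(\Lambda,j\eta)$ over the lattices whose dual contains $\eta$ as a primitive vector. Put
\[
h(\eta,t)=2\operatorname{Re}\sum_{j\geq1}\bar a(\eta,j)e^{2\pi ijt},\qquad
Y=\sum_{\pm\eta\text{ primitive}}h(\eta,\langle\eta,c\rangle),\qquad A=\E Y^2 .
\]
The hypothesis on subtori gives $|h|\leq s$.

By Poisson summation, $Y$ is the orthogonal projection of $\varphi$ onto the closed span of the centred sums $\sum_{z\in g\Q^d}f(z)-\int f$. By \eqref{eq:var} it is the centred sum of the function $G$ given by the Palm expectation of $\varphi$ minus $\E\varphi$. So $|G|\leq s$ and $\int G^2=A=\E(\varphi Y)\leq\rho$. The numbers $\bar a(\eta,j)$ are the values of the adelic Fourier transform of $G$.

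\emph{We claim that $\E Y^4\ll A^2+s^2A$.} We may convolve $Y$ with a probability measure on $\R^d$ whose Fourier transform has compact support. This preserves all the bounds above and makes the sums below converge absolutely. Let $\Sigma_2$ be the sum of the squares of the terms of $Y$. Let $\Sigma_4$ be the sum of the products of four distinct terms. Newton's identities give $Y^4\leq2\Sigma_4+O(\Sigma_2^2)$. The mean value formula for one and two vectors gives $\E\Sigma_2^2\ll s^2A+A^2$.

The mean of $\Sigma_4$ over $c$ is a sum over quadruples of pairwise non-parallel dual vectors with sum zero. By the adelic mean value formula for three vectors, the quadruples of rank three contribute $\int G^4\leq s^2A$.

In a quadruple of rank two the primitive directions are given by primitive vectors $w_1,\dots,w_4\in\Z^2$, in a basis of a primitive plane lattice. All the determinants $d_{ij}=\det(w_i,w_j)$ are nonzero. Let $t$ be the largest of $|d_{12}d_{34}|$, $|d_{13}d_{24}|$, $|d_{14}d_{23}|$. Apply the Cauchy--Schwarz inequality to the corresponding pairing, first in $c$ and then in the mean value formula for the basis. This bounds the contribution of $(w_i)$ by $O(A^2t^{-d/2})$.

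We count the $\mathrm{GL}_2(\Z)$-classes of $(w_i)$ with a given $t$. If the $d_{ij}$ have greatest common divisor $e$, then $e^2\mid t$, and the Pl\"ucker relation leaves $O(t/e^2)$ choices for the three products. These determine the $d_{ij}$ in $O(t^\eps)$ ways. The $d_{ij}$ determine the class in $O(e^2)$ ways. So there are $O(t^{1+\eps})$ classes. Since $d\geq5$, the sum over $t$ converges, and the claim follows.

By H\"older's inequality $A\leq\rho^{3/4}(\E Y^4)^{1/4}$. Hence
\begin{equation}\label{eq:A}
A\ll\rho\,(\rho^{1/4}+s^{1/2}).
\end{equation}

Now let $\Lambda_0$ have covolume $1/p$. Averaging over cosets removes the frequencies outside $\Lambda_0^*$. So the Fourier coefficient of $T_p\varphi$ at $j\eta$, with $\eta$ primitive in $\Lambda_0^*$, is the mean of $a(\Lambda,j\eta)$ over the sublattices $\Lambda$ of index $p$. The zero frequency contributes at most $\rho^2$ to $\E(T_p\varphi)^2$.

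The vector $\eta$ is primitive in $\Lambda^*$ for all but one $\Lambda$. By Parseval's identity the exceptional terms contribute $O(p^{1-d}\rho)$. For the other terms, apply the proof of Lemma \ref{lem:gap} to the stabiliser of $\eta$ in $\SL_d$, which is again $\ASL_{d-1}$. It shows that, given $\eta$, the mean square of the coefficient is
\[
\ll|\bar a(\eta,j)|^2+p^{-1/2}\,\E\bigl(|a(\Lambda,j\eta)|^2\bigm|\eta\bigr).
\]
Primitive vectors of $\Lambda_0^*$ have $1/p$ times the intensity of those of $\Lambda^*$. Summing over $j$ and integrating over $\eta$ therefore gives $O(p^{-1}(A+p^{-1/2}\rho))$. The lemma follows from \eqref{eq:A}.
\end{proof}

\subsection{The dimension of $\mathfrak L$}

\begin{lem}\label{lem:lie}
We have $\dim\mathfrak L<m\dim W$.
\end{lem}

\begin{proof}
We first recall the argument of \cite{KN} which shows that a finite-dimensional Lie algebra of polynomial vector fields on $\R^m$, containing the translations and $\mathfrak{so}(Q_0)$, has dimension at most $m^2+2m$. Pass to leading terms and adjoin the Euler field. This gives a graded Lie algebra $\mathfrak g=\bigoplus_{i\geq-1}\mathfrak g_i$ of no smaller dimension. If it is semisimple, the Killing form pairs $\mathfrak g_i$ with $\mathfrak g_{-i}$, and the bound follows. Otherwise it has a nonzero abelian ideal. Bracketing with translations and with $\mathfrak{so}(Q_0)$ shows that this ideal contains $\mathfrak g_{-1}$. Being abelian, it equals $\mathfrak g_{-1}$. Then $[\mathfrak g_i,\mathfrak g_{-1}]=0$ for $i\geq1$, so $\mathfrak g_i=0$ for $i\geq1$.

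The space $\mathfrak L$ is a Lie algebra, and it contains the translations and $\mathfrak{so}(Q_0)$. So its vector parts at any one label span a space of dimension at most $m^2+2m$. An element of $\mathfrak L$ whose vector part vanishes at a label acts there as a scalar, since it preserves a nonzero finite-dimensional space of polynomials.

Order the labels modulo $M$. Let $\overline W_j$ and $\overline{\mathfrak L}_j$ consist of the $j$th components of those elements of $W$ and $\mathfrak L$ whose earlier components vanish. Then $\overline{\mathfrak L}_jV\subset\overline W_j$, and $\overline W_j$ is invariant under translations and $\SO(Q_0)$. It is enough to show that $\dim\overline{\mathfrak L}_j\leq m\dim\overline W_j$ for all $j$, with strict inequality for $j=1$.

If $V\subset\overline W_j$, as happens for $j=1$, then $\dim\overline{\mathfrak L}_j\leq(m+1)^2<m\dim V$.

If $V\not\subset\overline W_j$, then $\overline{\mathfrak L}_j$ contains no nonzero scalar, so $\dim\overline{\mathfrak L}_j\leq m(m+2)$. This is enough when $\overline W_j$ contains a polynomial of degree at least two, since then $\dim\overline W_j\geq m+2$.

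There remains the case in which $\overline W_j$ consists of affine functions. Applying $(b,a)\in\overline{\mathfrak L}_j$ to $x_i$ and $x_i^2$ shows that $b$ and $2a-bx$ are constant. So $\dim\overline{\mathfrak L}_j\leq m+1$. If $(b,a)\neq0$, one of these images is not constant, and so $\dim\overline W_j=m+1$.
\end{proof}

\end{document}
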